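\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{case}[theorem]{Case}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Existence and convergence to the non-Gaussian fixed point in Dyson's hierarchical model}}
\author{Claude}
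\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Dyson's hierarchical ferromagnet with any block size, in the whole range $2<d<4$ of effective dimensions. We prove that its renormalization group has a non-Gaussian fixed point, which is unique in a natural class and has exactly one unstable even direction. At the critical temperature, the Ising model, the $\varphi^4$ model at any coupling and, more generally, models with concave single-spin magnetization all converge to this fixed point. They share the same non-classical critical exponents. For $d\geq4$ they all have a Gaussian limit. The proof rests on an intersection number argument for magnetization curves, in which the Ising spin plays the part of Heaviside initial data. It uses neither a small parameter nor a computer.

\vspace{0.2in}\noindent\textbf{Key words}. Hierarchical model, renormalization group, Wilson--Fisher fixed point, universality, zero-number argument.

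\vspace{0.1in}\noindent\textbf{2020 Mathematics Subject Classification}. 82B28, 82B27, 35K55, 35B05, 60F05
\end{abstract}

\section{Introduction}

Fix an integer $N\geq2$ and a number $1<c<N$, and put
\[
\lambda=\sqrt c/N,\qquad q=c/N,\qquad a=1/q-1 .
\]
This paper is about the iteration of the following map on even probability measures on $\R$:
\begin{equation}\tag{$R$}\label{R}
R\mu(dx)\ \propto\ e^{x^2/2}\,\mathrm{Law}\big(\lambda(X_1+\dots+X_N)\big)(dx),
\end{equation}
where the $X_i$ are independent with law $\mu$. The centered Gaussian $g$ of variance $a$ is a fixed point.

The map \eqref{R} is the exact renormalization group of the hierarchical ferromagnet of Dyson \cite{Dyson}. Given a single-spin law $\nu$ and an inverse temperature $\beta>0$, the spins $\varphi_1,\dots,\varphi_{N^n}$ have the Gibbs distribution $\langle\cdot\rangle_\beta$ proportional to
\[
\exp\Big(\frac\beta2\sum_{k=1}^n\lambda^{2k}\sum_{I}\Big(\sum_{x\in I}\varphi_x\Big)^2\Big)\prod_x\nu(d\varphi_x).
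\]
Here $I$ runs over the partition of $\{1,\dots,N^n\}$ into intervals of length $N^k$. Let $S_n=\sum_x\varphi_x$, and let $\nu_\beta$ be the image of $\nu$ under multiplication by $\sqrt\beta$. Then $\sqrt\beta\lambda^nS_n$ has law $R^n\nu_\beta$. The effective dimension $d\in(2,\infty)$ is defined by $c=N^{1-2/d}$, so that $d<4$ means $c^2<N$.

For an even probability measure $\mu$ we write
\[
f(h)=\int e^{hx}\mu(dx),\qquad u=\log f,\qquad m=u',\qquad p=m',\qquad \sigma^2=p(0),
\]
with a subscript when needed. Thus $m(h)$ is the magnetization in the field $h$, and $\sigma^2$ is the variance. We make one assumption on the spins.

\begin{assumption}\label{ass}
The law $\nu\neq\delta_0$ is even, $\int e^{Ax^2}d\nu<\infty$ for all $A$, and $m_\nu(h)/h$ is nonincreasing on $(0,\infty)$.
\end{assumption}

No smallness is involved, and the usual scalar models are covered.

\begin{case}[Ising spins]
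$\nu=\frac12(\delta_{-1}+\delta_1)$, for which $m_\nu=\tanh$.
\end{case}

\begin{case}[$\varphi^4$ and GHS spins]
$\nu\propto e^{-U(x)}dx$, where $U$ is even and $C^1$, $U'$ is convex on $[0,\infty)$, and $U(x)/x^2\to\infty$. Then $m_\nu$ is concave on $[0,\infty)$ \cite{EMN}. This includes $U=g_4x^4+g_2x^2$ for all $g_4>0$ and $g_2\in\R$.
\end{case}

\begin{case}[Lee--Yang spins]
$\nu\ne\delta_0$ is even and integrable as above, and $f_\nu$ has only imaginary zeros $\pm i\alpha_j$. Then $m_\nu(h)/h=\sum_j2/(\alpha_j^2+h^2)$; see \cite{Newman}.
\end{case}

Wilson's picture predicts that, for $2<d<4$, all these models converge at their critical point to one and the same non-Gaussian fixed point, with a single unstable direction. We recall what has been proved; see \cite{Bleher,Meurice} for surveys.

Bleher and Sinai established convergence to $g$ for $d>4$ and weak coupling \cite{BS1}. For $d=4-\eps$ with $\eps$ small, they constructed a non-Gaussian fixed point and derived the critical exponents for single-spin laws close to it \cite{BS2}; see also \cite{CE,GK}. Koch and Wittwer gave computer-assisted constructions of a fixed point for $d=3$ \cite{KW1,KW2,KW3}. Felder \cite{Felder} constructed fixed points for the formal limit $N\to1$, in which the fixed point equation becomes an ordinary differential equation. For Ising spins, Hara, Hattori and Watanabe \cite{HHW} proved convergence to $g$ for $N=2$, $d=4$, again with a computer.

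To our knowledge, three questions have remained open for the spin model: the existence of the fixed point throughout $2<d<4$, its uniqueness and hyperbolicity in that range, and the convergence of the critical Ising model to it for even one value $d<4$. Universality has been tested numerically to high accuracy \cite{GMO}. The perturbative character of the rigorous theory is discussed in the introduction of \cite{Hutch}. We answer the three questions.

\subsection{The notions of steepness and critical orbit}

Our starting point is an idea of Ducrot, Giletti and Matano \cite{DGM} from the theory of reaction-diffusion fronts. They observed that the $\omega$-limit orbits of a solution with Heaviside initial data are steeper than all entire solutions. Such orbits are then steeper than each other, and this yields at once the existence of the limiting fronts and the convergence to them. We apply this idea to magnetization curves.

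Let $\cS$ be the set of even probability measures $\mu\ne\delta_0$ such that $f_\mu$ is finite and $m_\mu(h)/h$ is nonincreasing on $(0,\infty)$.

\begin{definition}
We say that $\mu$ is \textbf{steeper than} $\tilde\mu$ if there are no $0<h_1<h_2$ with $m_\mu(h_1)<m_{\tilde\mu}(h_1)$ and $m_\mu(h_2)>m_{\tilde\mu}(h_2)$. We write $\mu\leq\tilde\mu$ if $m_\mu\leq m_{\tilde\mu}$ on $(0,\infty)$. The two measures are \textbf{ordered} if $\mu\le\tilde\mu$ or $\tilde\mu\le\mu$.
\end{definition}

Two measures that are steeper than each other are ordered. The monotonicity condition in $\cS$ says precisely that $\mu$ is steeper than every centered Gaussian.

\begin{definition}
An \textbf{orbit} is a sequence $(\mu_n)_{n\geq0}$ in $\cS$ with $\mu_{n+1}=R\mu_n$. An \textbf{entire orbit} is such a sequence indexed by $\mathbb Z$. An orbit, and each of its terms, is called \textbf{critical} if the variances $\sigma_n^2$ stay away from $0$ and $\infty$.
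\end{definition}

To measure distances we use $F_\mu(h)=f_\mu(h)e^{-ah^2/2}$. Let $W$ be a standard normal variable. Then $f_{R\mu}(h)\propto\E f_\mu(\lambda(h+W))^N$, and completing the square gives $F_{R\mu}=\cR F_\mu$, where
\begin{equation}\label{cR}
\cR F(h)=\frac{\E\,F(h/\sqrt c+W/\sqrt N)^N}{\E\,F(W/\sqrt N)^N}.
\end{equation}

\subsection{Main results}

\begin{theorem}[Existence of the non-Gaussian fixed point]\label{th1}
Let $c^2<N$. Then $R$ has exactly one fixed point $\mu^*\neq g$ in $\cS$. It is not Gaussian, and it has the following properties.
\begin{enumerate}[(i)]
\item It is steeper than every term of every entire orbit.
\item The derivative of $\cR$ at $F_{\mu^*}$ is a compact operator on the space of even continuous functions vanishing at $0$ and at infinity. It has a simple eigenvalue $\Lambda\in(1,N/c)$, and the rest of its spectrum lies in the open unit disc.
\end{enumerate}
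\end{theorem}

\begin{theorem}[Convergence of critical orbits]\label{th2}
Let $\mu\in\cS$ be critical.
\begin{enumerate}[(i)]
\item If $c^2<N$ and $\mu\neq g$, then $\|F_{R^n\mu}-F_{\mu^*}\|_\infty\to0$ exponentially fast.
\item If $c^2\geq N$, then $f_{R^n\mu}\to f_g$ locally uniformly.
\end{enumerate}
\end{theorem}

These two statements lead to the following one for the spin system.

\begin{theorem}[Universality]\label{th3}
Let Assumption \ref{ass} hold. There is $\beta_c\in(0,\infty)$ such that the limits
\[
\chi(\beta)=\lim_{n\to\infty}N^{-n}\langle S_n^2\rangle_\beta\quad(\beta<\beta_c),\qquad
M(\beta)^2=\lim_{n\to\infty}N^{-2n}\langle S_n^2\rangle_\beta\quad(\beta>\beta_c)
\]
exist in $(0,\infty)$. At $\beta=\beta_c$, the law of $\sqrt{\beta_c}\lambda^nS_n$ converges, with all its moments, to $\mu^*$ if $c^2<N$ and to $g$ if $c^2\geq N$. If $c^2<N$, then as $\beta\to\beta_c$,
\[
\chi(\beta)\asymp(\beta_c-\beta)^{-\gamma},\qquad M(\beta)\asymp(\beta-\beta_c)^{\hat\beta},\qquad
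\gamma=\frac{\log(N/c)}{\log\Lambda}>1,\quad \hat\beta=\frac{\log c}{2\log\Lambda}.
\]
\end{theorem}

Here $\asymp$ means that the ratio lies between two positive constants. The limit law and the exponents depend on $N$ and $c$ only, and $\gamma$ differs from its mean-field value $1$ for every $d<4$. We make no claim about vector spins or about laws outside $\cS$, where multicritical behavior is expected to occur.

\paragraph{Plan of the paper}
Section \ref{s2} turns \eqref{R} into a Burgers equation that is rescaled at integer times. The zero number then gives our fundamental lemma:
\begin{quote}
\textit{Every limit point of the critical Ising orbit is steeper than every term of every entire orbit.}
\end{quote}
In Section \ref{s3} we show that ordered critical measures are equal. The Ising orbit therefore has only one limit point, which is a fixed point. We also find a further monotonicity that is preserved by $R$, and settle the case $c^2\geq N$. In Section \ref{s4} this monotonicity gives hyperbolicity. A continuation argument then shows that certain nearly Gaussian orbits have the same limit as the Ising orbit. Every other non-Gaussian critical orbit is trapped between the two. The exponents follow from the local dynamics, along the lines of \cite{BS2,CE}.

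\section{Preliminaries}\label{s2}

\subsection{The recursion as a parabolic equation}

For $\mu\in\cS$ and $h>0$ we have
\begin{equation}\label{basic}
0<p(h)\leq m(h)/h\leq\sigma^2,\qquad \int x^4d\mu\leq3\sigma^4 ,
\end{equation}
the last inequality being $m'''(0)\leq0$. Hence $u(h+z)-u(h)-zm(h)\leq\sigma^2z^2/2$. This bounds the central moments of the tilted law $e^{hx}\mu(dx)/f(h)$ uniformly in $h$. So each derivative of $m$ of order at least one is bounded in terms of $\sigma$.

Under the tilted law, $(f''/f)'=\mathrm{Cov}(X^2,X)=\mathrm{Cov}(X^2,|X|\tanh(h|X|))$. Both entries increase with $|X|$, so
\begin{equation}\label{griff}
\tfrac12m''+mm'=\tfrac12(f''/f)'\geq0\qquad\text{for }h\geq0 .
\end{equation}

Convergence in $\cS$ will mean locally uniform convergence of $f$. It implies weak convergence and, since $f$ is entire with $|f(z)|\le f(|z|)$, convergence of all derivatives. By \eqref{basic}, the measures of $\cS$ with variance in a given compact subinterval of $(0,\infty)$ form a compact set.

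Let $\cS_0=\{\mu\in\cS:\lim_{h\to\infty}m(h)/h<a\}$. The function $u(h)/h^2$ is nonincreasing and has the same limit as $m(h)/2h$. Therefore $\mu\in\cS_0$ if and only if $F_\mu(h_0)<1$ for some $h_0>0$, and then
\begin{equation}\label{tail}
F_\mu(h)\leq F_\mu(h_0)^{h^2/h_0^2}\qquad\text{for }h\geq h_0 .
\end{equation}
It follows that $\cS_0$ is open in $\cS$, that convergence in $\cS_0$ is uniform convergence of $F$, and that small closed balls of $\cS_0$ for this distance are compact.

Given an orbit, let $\mu_t\propto e^{-(n+1-t)x^2/2}\mu_{n+1}$ for $n<t\leq n+1$. The limit $\mu_{n^+}$ is the law of $\lambda(X_1+\dots+X_N)$ with $X_i\sim\mu_n$. Let $m(t,h)$ be the magnetization of $\mu_t$. Up to a factor depending on $t$, the Laplace transform of $\mu_t$ solves the heat equation. Hence, as is classical for mean-field interactions, $m$ solves the Burgers equation:
\begin{equation}\tag{$E$}\label{E}
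\partial_tm=\tfrac12\partial_{hh}m+m\,\partial_hm\quad(n<t\leq n+1),\qquad m(n^+,h)=\sqrt c\;m(n,\lambda h).
\end{equation}

\subsection{Zero number}

As in \cite{DGM}, $SGN[w]$ denotes the word of successive signs of a function $w$ with finitely many sign changes, here on $(0,\infty)$. We write $A\lhd B$ if $A$ is a subword of $B$. Thus $\mu$ is steeper than $\tilde\mu$ when $SGN[m_\mu-m_{\tilde\mu}]\lhd[+\,-]$. This relation passes to limits.

The next lemma is the Sturm principle \cite{Matano,Angenent}. We recall its proof because our drift is unbounded.

\begin{lemma}\label{sturm}
Let $w$ be continuous on $[t_1,t_2]\times[0,\infty)$, of polynomial growth, with $w(t,0)=0$. Suppose that it is a classical solution for $t>t_1$ of
\[
\partial_tw=\tfrac12\partial_{hh}w+B\,\partial_hw+Vw,\qquad |B|\leq C(1+h),\quad|V|\leq C .
\]
If $w(t_1,\cdot)$ has finitely many sign changes, then $SGN[w(t_2,\cdot)]\lhd SGN[w(t_1,\cdot)]$. If $w(t_1,\cdot)\geq0$ is not identically zero, then $w(t_2,h)>0$ for $h>0$ and $\partial_hw(t_2,0)>0$.
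\end{lemma}

\begin{proof}
Divide $w$ by $e^{C't}(1+h^2)^k$ with $k$ and then $C'$ large. We may thus assume that $w\to0$ as $h\to\infty$ and that $V<0$. Each connected component of $\{w\neq0\}$ then meets $\{t=t_1\}$, since $|w|$ attains its maximum over the component and cannot do so at a later time. Points of $\{t=t_2\}$ with alternating signs can therefore be joined to $\{t=t_1\}$ by paths on which $w$ keeps its sign. Consecutive paths are disjoint, so their endpoints come in the same order. The last assertion is the strong maximum principle and Hopf's lemma.
\end{proof}

\begin{lemma}\label{inv}
Every $\mu\in\cS_0$ starts an orbit in $\cS_0$. Along any orbit, $\mu_t\in\cS$ for all $t$. For two orbits, $SGN[\tilde m(t,\cdot)-m(t,\cdot)]$ is nonincreasing in $t$. In particular, $R$ preserves order and steepness.
\end{lemma}

\begin{proof}
Suppose that $\mu_0\in\cS$ and $f_{R\mu_0}\leq Ce^{Ch^2}$. The convex functions $u(t,\cdot)$ are then $O(1+h^2)$, so $|m(t,h)|\leq C'(1+|h|)$ for $0<t\leq1$. Given $t_2\in(0,1]$ and any value $\alpha(t_2)>0$, solve $\alpha'=\alpha^2$ backward on $[0,t_2]$. Lemma \ref{sturm} applies to $m-\alpha(t)h$, with $B=m$ and $V=\alpha$. So $\mu_{t_2}$ is steeper than every centered Gaussian, that is, $\mu_{t_2}\in\cS$.

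This proves the second assertion. It also proves the first, because \eqref{cR} preserves positive functions that vanish at infinity. Finally, $w=\tilde m-m$ solves
\begin{equation}\label{diff}
\partial_tw=\tfrac12\partial_{hh}w+m\,\partial_hw+\tilde p\,w,\qquad w(n^+,h)=\sqrt c\;w(n,\lambda h).
\end{equation}
Lemma \ref{sturm} applies between integer times, and the rescaling does not change $SGN$.
\end{proof}

\subsection{The three types of orbits}

For $0\leq b\leq a$ and $s\geq0$, let $\nu^{b,s}$ be the convolution of $\frac12(\delta_{-s}+\delta_s)$ with the centered Gaussian of variance $b$. Its magnetization is $bh+s\tanh(sh)$. So $\nu^{b,s}\in\cS_0$ if $b<a$ and $s>0$.

By completing the square, $R^n\nu^{b,s}$ is the convolution of a Gaussian of variance $b_n$ with a measure supported in $[-s_n,s_n]$, where $(b_0,s_0)=(b,s)$ and
\begin{equation}\label{bs}
b_{n+1}=\frac{qb_n}{1-qb_n},\qquad s_{n+1}=\frac{\sqrt c\,s_n}{1-qb_n}.
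\end{equation}

\begin{lemma}\label{tri}
There are constants $K>a$ and $\kappa>0$ such that, for every orbit:
\begin{enumerate}[(i)]
\item $\sigma_n^2/q^n$ is nondecreasing, and $\sigma_n^{-2}-a^{-1}\geq q^{-n}(\sigma_0^{-2}-a^{-1})$;
\item if $\sigma_0^2>K$, then $\sigma_n^2$ increases and $\sigma_n^2/c^n$ has a limit in $[\kappa,\infty]$;
\item $\sigma_n^2/c^n$ is bounded, uniformly for $\mu_0$ in a compact subset of $\cS_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variance $\sigma^2(t)$ of $\mu_t$ satisfies $\sigma^2(n^+)=q\sigma_n^2$. Its derivative is $\frac12\mathrm{Var}_{\mu_t}(X^2)$, which lies in $[0,\sigma^4(t)]$ by \eqref{basic}. Thus $\sigma_{n+1}^2\geq q\sigma_n^2$ and $\sigma_{n+1}^{-2}\geq(q\sigma_n^2)^{-1}-1$. Since $a^{-1}=(qa)^{-1}-1$, this gives (i).

If $\sigma_n>1$, the Paley--Zygmund inequality and \eqref{basic} give $\mu_n(x>\sqrt{\sigma_n^2-1})\geq1/(6\sigma_n^4)$. Hence
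\[
\sigma_{n+1}^2\geq\int_n^{n+1}\sigma^2(t)\,dt=2\log\int e^{x^2/2}d\mu_{n^+}\geq c(\sigma_n^2-1)-2N\log(6\sigma_n^4).
\]
For $K$ large and $\sigma_n^2>K$, the right-hand side is at least $c\sigma_n^2(1-1/\sigma_n)\geq\sqrt c\,\sigma_n^2$. So $\sum1/\sigma_n$ is bounded by a geometric series, and (ii) follows.

On a compact subset of $\cS_0$ the variances are bounded, and $m(h)\leq bh$ for $h\geq h_0$ with common $b<a$ and $h_0$. So all its elements are $\leq\nu^{b,s}$ for one large $s$. In \eqref{bs}, $b_n\to0$ geometrically, hence $s_n=O(c^{n/2})$. Lemma \ref{inv} gives $\sigma_n^2\leq b_n+s_n^2$, which proves (iii).
\end{proof}

An orbit is thus \emph{subcritical} (some $\sigma_n^2<a$, and then $\sigma_n\to0$), \emph{supercritical} (some $\sigma_n^2>K$, and then $\sigma_n\to\infty$), or critical ($a\leq\sigma_n^2\leq K$ for all $n$). Along a critical orbit, $qa\leq\sigma^2(t)\leq K$, so $\mu_t$ stays in a compact subset of $\cS$.

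The relation $e^{-x^2/2}\mu_{n+1}\propto\mu_{n^+}$ passes to weak limits. Hence the set of critical measures is compact and $R$ is continuous on it. By diagonal extraction, every limit point of a critical orbit belongs to an entire critical orbit.

\subsection{Fundamental lemma on the Ising orbits}

\begin{lemma}\label{fund}
For $s>0$ and $n\geq0$, the measure $R^n\nu^{0,s}$ is steeper than every term of every entire orbit. So is every limit point of $(R^n\nu^{0,s})_n$.
\end{lemma}

\begin{proof}
Let $\mu\in\cS$ and $w=s\tanh(sh)-m(h)$. A direct computation gives
\[
\big(w\,f\cosh(sh)\big)'=(s^2-f''/f)\,f\cosh(sh).
\]
By \eqref{griff}, the sign word of the right-hand side is a subword of $[+\,-]$. Since $w(0)=0$, the same holds for $w$. Thus $\nu^{0,s}$ is steeper than every element of $\cS$. If $(\tilde\mu_k)$ is an entire orbit, apply this to $\tilde\mu_{k-n}$ and then use Lemma \ref{inv} for $n$ steps.
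\end{proof}

\section{Convergence of the critical Ising orbit}\label{s3}

\subsection{Growth of positive solutions}

\begin{lemma}\label{growth}
Let $m$ be the magnetization of a critical orbit. Let $y(t,h)>0$ be even in $h$, smooth between integer times, and such that for large $t$
\[
\cA y:=\partial_ty-\tfrac12\partial_{hh}y-\Big(m+\frac Bh\Big)\partial_hy=Vy,\qquad y(n^+,h)=y(n,\lambda h).
\]
Assume that $0\leq B(t,h)\leq2$ and that $\liminf_{t\to\infty}\inf_{|h|\leq H}V(t,h)>0$ for every $H$. Then $y(t,\cdot)\to\infty$ locally uniformly.
\end{lemma}

\begin{proof}
Let $\eta=\frac12c^{t-n-1}m^2$ for $n<t\leq n+1$. Then $\eta(n^+,h)=\eta(n,\lambda h)$, and by \eqref{E} and \eqref{basic},
\[
\cA\eta=\eta\log c-c^{t-n-1}\big(\tfrac12p^2+Bpm/h\big)\geq\eta\log c-3K^2 .
\]
By \eqref{griff}, $\partial_tm\geq0$ for $h\geq0$. Therefore
\[
m(t,h)\geq c^{k/2}\inf_nm(n,1)\qquad\text{for }t\geq k,\ h\geq\lambda^{-k}.
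\]
The infimum is positive by compactness. So each sublevel set of $\eta(t,\cdot)$ lies in a fixed bounded interval for all large $t$.

Put $A=(3K^2+1)/\log c$, and take $0<\eps<1/(2A)$ so small that $V>\eps(1+6K^2)$ on $\{\eta\leq A\}$ for large $t$. For large $t$ we also have $V\geq0$ on $\{\eta\leq1/\eps\}$. Let
\[
\underline y=\delta e^{\eps t/2}(1-\eps\eta).
\]
On $\{\eta\leq A\}$ we have $\cA\underline y\leq\eps(1+6K^2)\underline y$. On $\{A\leq\eta<1/\eps\}$ we have $\cA\underline y<0$. Hence $\cA\underline y<V\underline y$ wherever $\underline y>0$, from some integer time $t_0$ on.

Choose $\delta>0$ such that $\underline y<y$ at time $t_0$. The rescalings preserve this strict inequality. At a first contact point we would have $\cA(y-\underline y)\leq0$; at $h=0$ this uses $B\geq0$. That contradicts $\cA(y-\underline y)>V(y-\underline y)=0$. So $y>\underline y$ for $t\geq t_0$. Since $\eta\leq K^2h^2$ and $\eps$ can be taken arbitrarily small, the lemma follows.
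\end{proof}

\begin{corollary}\label{rigid}
Two ordered critical measures are equal. In particular, every critical measure other than $g$ is non-Gaussian and lies in $\cS_0$.
\end{corollary}

\begin{proof}
Let $\mu\leq\tilde\mu$ be distinct and critical, and put $y=(\tilde m-m)/m$. By Lemma \ref{sturm}, $y>0$ on $\R$ for $t>0$. By \eqref{diff}, $y$ satisfies the equation of Lemma \ref{growth} with $B=hp/m$ and $V=\tilde p$. The hypothesis on $V$ holds by compactness. Then $\tilde\sigma_n^2/\sigma_n^2-1=y(n,0)\to\infty$, which is impossible.

A Gaussian measure, or a measure of $\cS\setminus\cS_0$, is ordered with $g$. This gives the second assertion.
\end{proof}

\begin{corollary}\label{repel}
Let $\mu_0\neq g$ be critical. Then $y=-h^{-1}\partial_h(m/h)$ is positive on $\R$ for $t>0$. If $c^2<N$, the orbit does not converge to $g$.
\end{corollary}

\begin{proof}
The function $y$ is smooth, even and nonnegative, and $y(0,\cdot)\not\equiv0$. From \eqref{E},
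\[
\partial_ty=\tfrac12\partial_{hh}y+\Big(m+\frac2h\Big)\partial_hy+\Big(p+\frac{3m}h\Big)y,\qquad y(n^+,h)=\frac{q^2}N\,y(n,\lambda h).
\]
This is an equation with smooth coefficients for a radial function on $\R^5$. The strong maximum principle gives $y>0$.

The orbit of $g$ has magnetization $\alpha(t)h$, where $\alpha'=\alpha^2$, $\alpha(n)=a$ and $\alpha(n^+)=qa$. For $n<t\leq n+1$ let $\hat y=(N/c^2)^{t-n-1}y/\alpha^4$. Then $\hat y$ satisfies the equation of Lemma \ref{growth} with $B=2$ and
\[
V=p+3m/h-4\alpha+\log(N/c^2).
\]
If $\mu_n\to g$, then $V\to\log(N/c^2)>0$ locally uniformly, and so $y(n,0)\to\infty$. But $y(n,0)=-\frac13\partial_h^3m(n,0)$ is bounded.
\end{proof}

\subsection{Existence of the critical point and of the fixed point}

\begin{lemma}\label{crit}
Under Assumption \ref{ass}, there is exactly one $\beta_c$ such that $\nu_{\beta_c}$ is critical. The orbit of $\nu_\beta$ is subcritical for $\beta<\beta_c$ and supercritical for $\beta>\beta_c$.

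For $0\leq b<a$, there is exactly one $s(b)>0$ such that $\pi^b:=\nu^{b,s(b)}$ is critical. The function $s(b)$ is continuous and tends to $0$ as $b\to a$.
\end{lemma}

\begin{proof}
Assumption \ref{ass} gives $u_\nu(h)=o(h^2)$, so $\nu_\beta\in\cS_0$. Both families $\beta\mapsto\nu_\beta$ and $s\mapsto\nu^{b,s}$ are continuous in $\cS_0$ and strictly increasing. Their variances go from below $a$ to infinity. By \eqref{cR}, $R$ is continuous on $\cS_0$. The subcritical and the supercritical parameters thus form two disjoint nonempty open intervals. The remaining parameters are critical, and by Corollary \ref{rigid} there is only one.

We have $s(b)^2\leq K$. If $(b_j,s(b_j))\to(b,s)$, then $\nu^{b,s}$ is critical. For $b<a$ this forces $s=s(b)$. For $b=a$ we have $\nu^{a,s}\geq g$, and Corollary \ref{rigid} forces $s=0$.
\end{proof}

\begin{lemma}\label{ising}
The critical Ising orbit $R^n\pi^0$ converges to a fixed point $\mu^*$, which is steeper than every term of every entire orbit. If $c^2<N$, then $\mu^*$ is not Gaussian.
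\end{lemma}

\begin{proof}
Any two limit points lie on entire critical orbits. By Lemma \ref{fund} they are steeper than each other, hence ordered. By Corollary \ref{rigid} they are equal. So the orbit converges, and its limit is fixed because $R$ is continuous on critical measures. The last assertion follows from Corollaries \ref{rigid} and \ref{repel}.
\end{proof}

\subsection{Monotone ratios and an invariant class}

Fix an orbit and times $0\leq\tau\leq t\leq1$, where $\tau=0$ stands for $0^+$. The function
\begin{equation}\label{P}
P_{\tau,t}w(h)=\frac{\E\,(f_{\mu_\tau}w)(h+\sqrt{t-\tau}\,W)}{\E\,f_{\mu_\tau}(h+\sqrt{t-\tau}\,W)}
\end{equation}
solves $\partial_tw=\frac12\partial_{hh}w+m\partial_hw$. Its derivative in $h$ solves $\cQ v=0$, where
\[
\cQ v:=\partial_tv-\tfrac12\partial_{hh}v-\partial_h(mv).
\]
Let $\cV$ be the Banach space of odd continuous functions with $\sup|v|/(1+|h|)<\infty$. Since $m$ has bounded derivatives, the Cauchy problem for $\cQ$ is well posed in $\cV$, by the Feynman--Kac formula. Its solution operators $Q_{\tau,t}$ are uniformly bounded on $\cV$, and are continuous for locally uniform convergence on bounded sets. We have $(P_{\tau,t}w)'=Q_{\tau,t}w'$ when $w'\in\cV$.

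From now on, signs and monotonicity refer to the variable $h\in(0,\infty)$.

\begin{lemma}\label{ratio}
Let $\phi>0$ and $v$ be bounded in $\cV$ on the time interval $[\tau,t]$, with $\cQ\phi=0$.
\begin{enumerate}[(i)]
\item If $\cQ v=0$ and $v/\phi$ is nonincreasing (or nondecreasing) at time $\tau$, then it is so at time $t$.
\item Let $\cQ v=Vv$, where $V$ is smooth, even, bounded, nonnegative and nonincreasing. If $v/\phi$ is nonnegative and nonincreasing at time $\tau$, then it is so at time $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ratio is nonincreasing if and only if $SGN[v-\theta\phi]\lhd[+\,-]$ for all $\theta\in\R$. So (i) follows from Lemma \ref{sturm}. For (ii), solve
\[
v(t)=Q_{\tau,t}v(\tau)+\int_\tau^tQ_{t',t}(Vv)(t')\,dt'
\]
by Picard iteration. The property in question is preserved by $Q_{t',t}$, by multiplication by $V$, by sums and by limits.
\end{proof}

For $\mu\in\cS$, consider the smooth even function
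\[
G=-\frac{m''}{m\,m'} .
\]
By \eqref{griff}, $G\leq2$. Let $\cK$ be the closed subset of $\cS$ on which $G$ is nonnegative and nonincreasing. For $\nu^{b,s}$ with $s>0$,
\[
G=\frac{2}{\big(1+bh\coth(sh)/s\big)\big(1+b\cosh^2(sh)/s^2\big)},
\]
and hence $\nu^{b,s}\in\cK$.

\begin{lemma}\label{K}
If an orbit starts in $\cK$, then $\mu_t\in\cK$ for all $t$. In particular, $\mu^*\in\cK$.
\end{lemma}

\begin{proof}
It is enough to treat $0<t\leq1$. We have $G(0^+,h)=G(0,\lambda h)/N<2$. The function $\phi=\partial_tm=mp(1-G/2)$ solves $\cQ\phi=0$. It is positive at time $0^+$, hence afterwards.

The function $-\partial_{hh}m$ solves $\cQ v=2pv$, so it stays nonnegative by Lemma \ref{sturm}. Thus $2p$ is nonincreasing. Lemma \ref{ratio}(ii) now shows that $-\partial_{hh}m/\phi=G/(1-G/2)$ stays nonincreasing, and therefore so does $G$.
\end{proof}

We will use two more identities that follow from \eqref{E}. With $v=mp$,
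\begin{equation}\label{ident}
\cQ m=-v,\qquad \cQ v=pG\,v .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Let $c^2\geq N$. We first show that $\mu^*=g$. Since $-\partial_{hh}m=Gv$ and $\cQ(Gv)=2pGv$, the second identity in \eqref{ident} gives
\begin{equation}\label{Geq}
\partial_tG=\tfrac12\partial_{hh}G+\Big(m+\frac pm-Gm\Big)\partial_hG+pG(2-G).
\end{equation}
Along the orbit of $\mu^*$, expand $G=G_0(t)-G_1(t)h^2+G_2(t)h^4+\cdots$, where $G_1\geq0$. Then $p=\sigma^2-\frac12G_0\sigma^4h^2+\cdots$. From \eqref{E} and \eqref{Geq},
\[
(\sigma^2)'=\sigma^4(1-G_0/2),\qquad G_0'=-3G_1+\sigma^2G_0(2-G_0),\qquad (G_0/\sigma^4)'=-3G_1/\sigma^4\leq0 .
\]
The rescaling multiplies $G_0/\sigma^4$ by $N/c^2\leq1$, and this quantity has the same value at times $0$ and $1$.

Suppose $G_0(0)>0$. Then $G_1\equiv0$ and $G_0>0$ on $(0,1]$. Monotonicity of $G$ now gives $G_2\leq0$. The coefficient of $h^2$ in \eqref{Geq} reads
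\[
0=10\,G_2-\tfrac12\sigma^4G_0^2(2-G_0).
\]
This is impossible for small $t>0$, when $G_0<2$. Hence $G_0(0)=0$ and $G(0,\cdot)\equiv0$. So $\mu^*$ is Gaussian, and $\mu^*=g$.

Let $\tilde\mu$ be a limit point of any critical orbit. By Lemma \ref{ising}, $g$ is steeper than $\tilde\mu$. Conversely $\tilde\mu\in\cS$ is steeper than $g$. By Corollary \ref{rigid}, $\tilde\mu=g$.
\end{proof}

\section{Convergence to the non-Gaussian fixed point}\label{s4}

In this section $c^2<N$. In the first two subsections, $\mu$ is any non-Gaussian fixed point in $\cK$; we do not yet know that $\mu=\mu^*$.

\subsection{Hyperbolicity}

By Corollary \ref{rigid}, $\mu\in\cS_0$. So $F=F_\mu$ has Gaussian decay, by \eqref{tail}. Let $\cX$ be the space of even continuous functions $w$ with $w(0)=0$ and $Fw\to0$ at infinity, with norm $\sup F|w|$. We represent $\tilde\mu\in\cS_0$ by $w=F_{\tilde\mu}/F-1\in\cX$. In this coordinate $R$ becomes
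\[
\Phi(w)=\cR(F(1+w))/F-1 ,
\]
which is smooth near $0$ by \eqref{cR}. In terms of \eqref{P} for the orbit of $\mu$,
\begin{equation}\label{Phi}
1+\Phi(w)\ \propto\ P_{0,1}\big[(1+w(\lambda\,\cdot))^N\big].
\end{equation}

Let $L=\Phi'(0)$. Up to a constant factor and a term of rank one, $F\,Lw$ equals $\E\,(F^Nw)(h/\sqrt c+W/\sqrt N)$. For $w$ in the unit ball, these functions are equicontinuous and tend to $0$ uniformly at infinity. Hence $L$ is compact. By \eqref{Phi}, if $w'\in\cV$ then
\[
(Lw)'=\Gamma w',\qquad\text{where }\ \Gamma=Q_{0,1}J,\quad (J\phi)(h)=\sqrt c\,\phi(\lambda h).
\]

\begin{lemma}\label{hyp}
The operator $L$ has a simple eigenvalue $\Lambda\in(1,N/c)$, with an eigenfunction $\psi$ such that $0<\psi'\leq Ch$ for $h>0$. The rest of its spectrum lies in the open unit disc.
\end{lemma}

\begin{proof}
We write $m$ and $v=mp$ for the common values of $m(t)$ and $v(t)$ at times $0$ and $1$. Then $m(0^+)=Jm$ and $v(0^+)=qJv$. Duhamel's formula and \eqref{ident} give
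\begin{align}
\Gamma m-m&=z:=\int_0^1Q_{\tau,1}v(\tau)\,d\tau,\label{D1}\\
v-q\Gamma v&=\int_0^1Q_{\tau,1}(pGv)(\tau)\,d\tau .\label{D2}
\end{align}
Both right-hand sides are positive, the second one because $G\geq0$ and $G\not\equiv0$.

\paragraph{Step 1: The eigenfunction.}
Let $\mathcal D$ be the cone of positive $\phi\in\cV$ such that $v/\phi$ is nonincreasing and $m/\phi$ is nondecreasing. It is convex, as one sees by taking reciprocals. It contains $m$ because $p$ is nonincreasing.

We claim that $\Gamma\mathcal D\subset\mathcal D$. Let $\phi\in\mathcal D$ and $\phi(t)=Q_{0,t}J\phi$. By Lemma \ref{K}, $pG$ is nonnegative and nonincreasing. So Lemma \ref{ratio}(ii) and \eqref{ident} show that $v(t)/\phi(t)$ is nonincreasing for $0<t\leq1$. By Lemma \ref{ratio}(i), the integrands of \eqref{D1} and \eqref{D2}, divided by $\Gamma\phi$, are nonincreasing, while $\Gamma m/\Gamma\phi$ is nondecreasing. Hence $m/\Gamma\phi=(\Gamma m-z)/\Gamma\phi$ is nondecreasing, which proves the claim.

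For $\phi\in\mathcal D$ and $0<h<h'$,
\[
\frac{p(h')}{p(h)}\leq\frac{(\phi/m)(h')}{(\phi/m)(h)}\leq1 .
\]
So $\{\phi\in\mathcal D:\phi(1)=1\}$ is compact for locally uniform convergence, and its elements are bounded by $Cm$. The Schauder--Tychonoff theorem, applied to $\phi\mapsto\Gamma\phi/(\Gamma\phi)(1)$, gives $\phi\in\mathcal D$ and $\Lambda>0$ with $\Gamma\phi=\Lambda\phi$. We fix this $\phi$ and set $\psi(h)=\int_0^h\phi$. Then $L\psi=\Lambda\psi$.

\paragraph{Step 2: The ratio $\xi=z/\phi$ is strictly decreasing.}
Suppose that $\xi$ is constant on an interval. The integrands of \eqref{D1}, divided by $\phi$, are nonincreasing and continuous in $\tau$. So each of them is constant on that interval, and at $\tau=1$ we find that $v/\phi$ is.

The function $\phi=\Lambda^{-1}\Gamma\phi$ is real analytic by \eqref{P}, and so is $v$. Thus $v$ is a multiple of $\phi$, and so is the left-hand side of \eqref{D2}. The same argument applied to \eqref{D2} shows that $pG$ is constant. Since $p>0$ and $G\geq0$ are both nonincreasing, either $G\equiv0$ or $p$ is constant. In both cases $\mu$ is Gaussian, a contradiction.

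\paragraph{Step 3: Contraction modulo $\psi$.}
Let $\xi_k=\Gamma^kz/\phi$. By Lemma \ref{ratio}(i), $\xi_k$ is nonincreasing and $\Gamma^nm/\phi$ is nondecreasing. By \eqref{D1}, $\sum_{k<n}\xi_k=\Gamma^nm/\phi-m/\phi$. Therefore
\begin{equation}\label{sum}
\sum_{k\geq0}|\xi_k(h)-\xi_k(1)|\leq\big|(m/\phi)(h)-(m/\phi)(1)\big|\qquad\text{for all }h>0 .
\end{equation}

Consider the functions $w\in\cX$ with $w'=\theta(\xi)\phi$ on $(0,\infty)$, where $\theta$ is bounded and Lipschitz. They are dense in $\cX$. Indeed, the functions with $w'\in C_c(0,\infty)$ are dense. By Step 2 these have the above form with $\theta$ continuous and compactly supported. A uniform error $\eps$ on $\theta$ changes $w$ by at most $\eps\psi$.

Let $\theta$ have Lipschitz constant $1$, and put $\omega_k=\Gamma^kw'/\phi$. The functions $\xi\pm\theta(\xi)$ are nonincreasing. By Lemma \ref{ratio}(i), so are $\xi_k\pm\omega_k$. Hence $|\omega_k(h)-\omega_k(1)|\leq|\xi_k(h)-\xi_k(1)|$. Multiplying \eqref{sum} by $\phi$, we get
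\[
\sum_{k\geq0}\big|(L^kw-\omega_k(1)\psi)'(h)\big|\leq m(h)+C\phi(h)\leq C'h .
\]
So $L^kw-\omega_k(1)\psi$ tends to $0$ locally uniformly and is bounded by $C'h^2$. It therefore tends to $0$ in $\cX$.

Let $\bar L$ be the compact operator induced by $L$ on $\cX/\R\psi$. We have shown that $\bar L^kw\to0$ for a dense set of $w$. The Riesz projection for the spectrum of $\bar L$ outside the open unit disc has finite rank, and no nonzero vector in its range tends to $0$ under iteration. So this projection vanishes on a dense set, and is zero. The spectral radius of $\bar L$ is thus less than $1$.

\paragraph{Step 4: Bounds on $\Lambda$.}
By \eqref{D1}, $L^nu\geq u$ for all $n$. So the spectral radius of $L$ is at least $1$. By Step 3, $\Lambda\geq1$ is a simple eigenvalue and the rest of the spectrum lies in the open unit disc. In particular $\Lambda^{-n}L^nw\to\ell(w)\psi$, where $\ell$ is a continuous linear form with $\ell\circ L=\Lambda\ell$ and $\ell(\psi)=1$.

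If $0\leq w'\in\cV$, then $\ell(w)\geq0$. If moreover $w'>0$, then $\ell(w)>0$. Otherwise $\ell$ would vanish on all functions whose derivative is bounded in modulus by a multiple of $w'$, and these are dense. Applying $\ell$ to the primitives of \eqref{D1} and \eqref{D2} now gives
\[
(\Lambda-1)\,\ell(u)>0,\qquad(1-q\Lambda)\,\ell(m^2/2)>0 .
\]
Hence $1<\Lambda<1/q$.
\end{proof}

\subsection{Orbits near the fixed point}

Choose an equivalent norm on $\ker\ell$ for which $L$ has norm at most $\rho<1$. Renorm $\cX$ by $\|w\|=\max\{|\ell(w)|,\|w^s\|\}$, where $w^s=w-\ell(w)\psi$. Near $0$,
\begin{equation}\label{C2}
\|\Phi(w)-\Phi(\tilde w)-L(w-\tilde w)\|\leq C_0(\|w\|+\|\tilde w\|)\,\|w-\tilde w\| .
\end{equation}
Write $B_r$ for the closed ball of radius $r$. Fix $\eps>0$ so small that \eqref{C2} holds on $B_{2\eps}$, that the measures of $\cS_0$ in $B_{2\Lambda\eps}$ form a compact set, and that $\delta=4C_0\eps$ satisfies
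\[
\rho+\delta<1<\Lambda-\delta,\qquad\Lambda+\delta<(\Lambda-\delta)^2 .
\]
Call a vector $D$ \emph{unstable} if $\|D\|=|\ell(D)|$. For $w,\tilde w\in B_{2\eps}$, put $D=w-\tilde w$ and $D_1=\Phi(w)-\Phi(\tilde w)$. Then \eqref{C2} gives:
\begin{enumerate}[(A)]
\item if $D\neq0$ is unstable, so is $D_1$, and $\big|\|D_1\|/\|D\|-\Lambda\big|\leq C_0(\|w\|+\|\tilde w\|)\leq\delta$;
\item if $D_1$ is not unstable, then $\|D_1\|\leq(\rho+\delta)\|D\|$.
\end{enumerate}
The next claim adapts the usual inclination argument to our order relation.

\begin{claim}\label{exit}
Consider a sequence of orbits in $\cS_0$. Suppose that the $j$-th one spends $k_j\to\infty$ consecutive steps in $B_\eps$, and that its next term $\tilde\mu^j$ lies outside $B_\eps$. Then $(\tilde\mu^j)$ is relatively compact in $\cS_0$, and none of its limit points is critical.
\end{claim}

\begin{proof}
Compactness holds because $\tilde\mu^j\in B_{2\Lambda\eps}$. Let $w_0$ represent a limit point. Then $\|w_0\|\geq\eps$, and diagonal extraction gives $w_{-k}\in B_\eps$, $k\geq1$, with $\Phi(w_{-k})=w_{-k+1}$.

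Each $w_{-k}$, $k\ge0$, is unstable. Otherwise, by (A), no earlier term is unstable, and (B) gives $w_{-k}=0$, hence $w_0=0$. So $\|w_{-k}\|=O((\Lambda-\delta)^{-k})$ by (A). Iterating the bound $\|w^s_{-k}\|\leq\rho\|w^s_{-k-1}\|+C_0\|w_{-k-1}\|^2$ then gives $\|w_{-k}^s\|=O((\Lambda-\delta)^{-2k})$.

Let $\hat w_k=\exp(\ell(w_{-k})\psi)-1$. Since $0\leq\psi\leq Ch^2$ and $F$ has Gaussian decay, $\|\hat w_k-w_{-k}\|=O((\Lambda-\delta)^{-2k})$ for large $k$. The map $\Phi$ is $(\Lambda+\delta)$-Lipschitz on $B_{2\eps}$. By the choice of $\delta$, it follows that $\Phi^k(\hat w_k)\to w_0$.

The function $1+\hat w_k$ is positive and monotone. By Lemma \ref{sturm} and approximation, $P_{0,1}$ preserves monotonicity of even functions. So, by \eqref{Phi}, $\Phi^k(\hat w_k)$ is monotone, and so is $w_0$. This means that the limit point is ordered with $\mu$. It differs from $\mu$, so it is not critical, by Corollary \ref{rigid}.
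\end{proof}

\begin{lemma}\label{local}
Every critical orbit that starts close enough to $\mu$ converges to $\mu$ exponentially fast in $\cX$.
\end{lemma}

\begin{proof}
The set of critical measures is closed. So, by Claim \ref{exit}, a critical orbit that starts close enough to $\mu$ never leaves $B_\eps$. By (A) with $\tilde w=0$, none of its nonzero terms is unstable. The conclusion follows from (B).
\end{proof}

\subsection{Convergence of all critical orbits}

The following proof adapts Matano's use of the zero number to get eventual monotonicity at a boundary point \cite{Matano}.

\begin{lemma}\label{pib}
For every $b\in[0,a)$, $R^n\pi^b\to\mu^*$.
\end{lemma}

\begin{proof}
We first show that the orbit $(\mu_n)$ of $\pi^b$ converges. For $b=0$ this is Lemma \ref{ising}. For $b>0$, let $w(t,h)=m(t+1,h)-m(t,h)$. In \eqref{bs} we have $b_1<b$, so $w(0,h)\to-\infty$ as $h\to\infty$. Being analytic on $\R$, $w(0,\cdot)$ has finitely many sign changes.

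By Lemma \ref{inv}, $SGN[w(t,\cdot)]$ is constant for large $t$. Hence $\partial_hw(t,0)=\sigma^2(t+1)-\sigma^2(t)$ is eventually nonnegative or eventually nonpositive. So $\sigma^2(n+\tau)$ converges for every $\tau\in(0,1]$. Consequently
\[
\int e^{-\theta x^2/2}d\mu_{n+1}=\exp\Big(-\frac12\int_{1-\theta}^1\sigma^2(n+\tau)\,d\tau\Big)
\]
converges for every $\theta\in[0,1]$. These integrals determine an even measure, so the orbit has a single limit point $\mu^b$.

The limit $\mu^b$ is a fixed point. It lies in $\cK$ by Lemma \ref{K}, and it is not Gaussian by Corollaries \ref{rigid} and \ref{repel}. So Lemma \ref{local} applies to it. For fixed $n$, the critical measure $R^n\pi^{b}$ depends continuously on $b$. Therefore $b\mapsto\mu^b$ is locally constant on $[0,a)$, and $\mu^b=\mu^0=\mu^*$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th2}(i) and \ref{th1}]
Let $\mu\neq g$ be critical. After replacing $\mu$ by $R\mu$, Corollary \ref{repel} shows that $y_\mu=-h^{-1}(m_\mu/h)'$ is positive on $\R$. By Corollary \ref{rigid}, there is $H>0$ with $m_\mu(H)/H<a$.

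As $b\to a$ we have $s(b)\to0$, and so $y_{\pi^b}=O(s(b)^4)$ tends to $0$ uniformly on $[0,H]$. Choose $b\in(m_\mu(H)/H,a)$ with $y_{\pi^b}<y_\mu$ on $[0,H]$. Then $(m_\mu-m_{\pi^b})/h$ is decreasing on $(0,H]$ and negative on $[H,\infty)$. Hence $\mu$ is steeper than $\pi^b$.

Let $\tilde\mu$ be a limit point of $R^n\mu$. By Lemmas \ref{inv} and \ref{pib}, $\tilde\mu$ is steeper than $\mu^*$. By Lemma \ref{ising}, $\mu^*$ is steeper than $\tilde\mu$. By Corollary \ref{rigid} they are equal. So $R^n\mu\to\mu^*$, and Lemma \ref{local} gives the exponential rate. This proves Theorem \ref{th2}(i).

Every fixed point in $\cS$ is critical, so uniqueness in Theorem \ref{th1} follows. The other assertions of that theorem are Lemmas \ref{ising} and \ref{hyp}.
\end{proof}

\subsection{The critical exponents}

\begin{proof}[Proof of Theorem \ref{th3}]
The variance of $R^n\nu_\beta$ is $\sigma_n^2=\beta\lambda^{2n}\langle S_n^2\rangle_\beta$. Thus
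\begin{equation}\label{chiM}
\beta\chi(\beta)=\lim\sigma_n^2/q^n,\qquad\beta M(\beta)^2=\lim\sigma_n^2/c^n .
\end{equation}
For every $c\in(1,N)$, these limits exist in $(0,\infty)$ on the stated sides of $\beta_c$, by Lemmas \ref{tri} and \ref{crit}. The convergence at $\beta_c$ is Theorem \ref{th2}.

It remains to find the exponents when $c^2<N$. Let $w_n(\beta)\in\cX$ represent $R^n\nu_\beta$ in the coordinate centered at $\mu^*$. Since $u_\nu=o(h^2)$, it is a $C^1$ function of $\beta$. The sequence $w_n(\beta_c)$ tends to $0$ geometrically, so it lies in $B_{\eps/2}$ for $n\geq n_0$.

Let a dot denote the derivative in $\beta$ at $\beta_c$. The function $\dot m$ is the solution in $\cV$ of \eqref{diff} with $\tilde p=p$ and initial value $(m+hp)/2\beta_c>0$. As in Corollary \ref{rigid}, Lemma \ref{growth} gives $\dot m/m\to\infty$ locally uniformly. Since $\dot w_n=(1+w_n)\dot u_n$, we get $\|\dot w_n\|\to\infty$. Pick $n_1>n_0$ with $\|\dot w_{n_1}\|>\|\dot w_{n_1-1}\|$.

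Put $D_n=w_n(\beta)-w_n(\beta_c)$. For $\beta\neq\beta_c$ close to $\beta_c$, we have $\|D_{n_1}\|\asymp|\beta-\beta_c|$ and $\|D_{n_1}\|>\|D_{n_1-1}\|$. By (B), $D_{n_1}$ is unstable. By (A), $\|D_n\|$ then grows geometrically up to the first time $n(\beta)>n_1$ at which $w_n(\beta)\notin B_\eps$. At that time $\|D_n\|\asymp1$. In particular, the sum of $\|w_n(\beta)\|+\|w_n(\beta_c)\|$ over $n_1\leq n<n(\beta)$ is bounded independently of $\beta$. Multiplying the estimates in (A), we obtain
\begin{equation}\label{nbeta}
\Lambda^{n(\beta)}\,|\beta-\beta_c|\asymp1 .
\end{equation}

By Claim \ref{exit}, the limit points of $R^{n(\beta)}\nu_\beta$ as $\beta\to\beta_c$ form a compact set of non-critical measures in $\cS_0$. The orbit of each of them eventually satisfies $\sigma^2<a/2$ or $\sigma^2>K$. These two conditions are open and are preserved by $R$. By compactness there is a fixed $k$ such that, for $\beta$ close to $\beta_c$,
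\[
\sigma^2_{n(\beta)+k}<a/2\ \text{ if }\beta<\beta_c,\qquad\sigma^2_{n(\beta)+k}>K\ \text{ if }\beta>\beta_c .
\]
Moreover $R^{n(\beta)}\nu_\beta$ stays in a compact subset of $\cS_0$, so $\sigma^2_{n(\beta)}\asymp1$. Apply Lemma \ref{tri} from the times $n(\beta)$ and $n(\beta)+k$. Together with \eqref{chiM}, it gives
\[
\chi(\beta)\asymp q^{-n(\beta)},\qquad M(\beta)^2\asymp c^{-n(\beta)} .
\]
The two exponents now follow from \eqref{nbeta}, and $\gamma>1$ because $\Lambda<N/c$.
\end{proof}

\end{document}
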